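# Lipschitz extension from subsets of $L_p$ and the random operator of a stable series

Claude

*Autonomous unpublished manuscript*

We study how much the Lipschitz constant must grow when a Banach space valued map is extended from a subset of $L_p$ to the whole space. For $1<p\le 2$, the loss is shown to be $O((\log\lambda)^{1/p})$ for $\lambda$-doubling subsets and $O((\log n/\log\log n)^{1/p})$ for $n$-point subsets, with constants independent of $p$. The first bound proves a conjecture of Naor and Ren for every $1<p<2$. The second improves a theorem of Lee and Naor, even in Hilbert space. For fixed $p>2$, we obtain $O(\sqrt{\log n/\log\log n})$. The main tool is the random operator which represents a $p$-stable law as a mixture of Gaussian ones. Here it appears as the logarithmic derivative of a family of Poisson intensities. As an application, we find the sharp order of the separation modulus of doubling subsets of $L_p$, uniformly in $1<p\le2$.

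*Keywords:* doubling sets; Lipschitz extension; metric entropy; Poisson processes; random operators; random partitions; stable laws

## 1. Introduction

Let $E$ be a real Banach space and let $D\subseteq E$ be non-empty. Denote by $\mathsf e(E,D)$ the infimum of all $K$ such that, for every Banach space $Z$, each $1$-Lipschitz map $f:D\to Z$ has a $K$-Lipschitz extension $F:E\to Z$. The extension problem, which goes back to Johnson and Lindenstrauss (1984), Marcus and Pisier (1984) and Johnson, Lindenstrauss and Schechtman (1986), asks how this quantity depends on the size of $D$.

We use two notions of size. The first is cardinality, for which we put
$$\mathsf e_n(E):=\sup\{\mathsf e(E,D): |D|\le n\}.$$
The second is a bound on the metric entropy at each scale. Let $B(x,r)$ be the closed ball in $E$ with center $x$ and radius $r$. For an integer $\lambda\ge2$, the set $D$ is *$\lambda$-doubling* if every set $D\cap B(a,2r)$, $a\in D$, $r>0$, can be covered by $\lambda$ balls of radius $r$ centered in $D$.

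Throughout, $n\ge3$ and $L_p=L_p[0,1]$. The letters $c$ and $C$ denote positive absolute constants, and $C_p$ depends only on $p$. Their values may change from line to line.

The following estimates have long been the reference point.

**Proposition 1.1 (Lee and Naor (2005)).**

(a) *For every $E$, we have $\mathsf e_n(E)\le C\log n/\log\log n$. If $D$ is $\lambda$-doubling, then $\mathsf e(E,D)\le C\log\lambda$.*

(b) *If $1<p\le2$, then $\mathsf e_n(L_p)\le C_p(\log n)^{1/p}$.*

For $p\ge2$, there has been recent progress on both notions of size.

**Proposition 1.2 (Naor and Ren (2026)).** *Let $2\le p<\infty$. Then $\mathsf e_n(L_p)\le Cp^2\sqrt{\log n}$, and $\mathsf e(L_p,D)\le C_p\sqrt{\log\lambda}$ for every $\lambda$-doubling $D\subseteq L_p$.*

Section 1.2 of Naor and Ren (2026) leaves three points open.

1. It is conjectured there that $\mathsf e(L_p,D)=o(\log\lambda)$ also holds for $1\le p<2$.
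2. The possibility is raised that $\sqrt{\log n}$ is the true order of $\mathsf e_n(L_p)$ for $p\ge2$, in particular for Hilbert space.
3. The best available constant in Proposition 1.1(b) is of order $1/(p-1)$; see also Naor (2024). Thus, (b) does not turn into (a) as $p\to1$.

Our result addresses all three.

**Theorem 1.3.** *Let $1<p<\infty$ and $\theta:=\max(1/p,1/2)$.*

(a) *For every $\lambda$-doubling $D\subseteq L_p$,*
$$\mathsf e(L_p,D)\le C_p(\log\lambda)^\theta .$$

(b) *For every $n\ge3$,*
$$\mathsf e_n(L_p)\le C_p\Big(\frac{\log n}{\log\log n}\Big)^{\theta}.$$

(c) *For $1<p\le2$, both constants may be chosen independent of $p$.*

*The extension $F$ depends linearly on $f$ and takes its values in the closed convex hull of $f(D)$.*

We prove this theorem in Section 4.2.

For $p\ge2$, part (a) is already contained in Proposition 1.2. For $1<p<2$, it proves the conjecture of Naor and Ren. We do not settle the endpoint $p=1$ of that conjecture. Part (b) improves Propositions 1.1(b) and 1.2 for every fixed $p\in(1,\infty)$. In particular, $\mathsf e_n(L_p)=o(\sqrt{\log n})$ for each finite $p\ge2$, which rules out the possibility in point 2. By (c), the bounds pass into those of Proposition 1.1(a) as $p\to1$.

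The method comes from the theory of stable processes. Aurzada, Lifshits and Linde (2009) study a stable vector through a random operator $v$ with values in $\ell_2$, built from the series of LePage, Woodroofe and Zinn (1981). They make a Hilbert space estimate conditionally on $v$, combine it with metric entropy and then average over $v$. The same operator underlies the work of Marcus and Pisier (1984), on which Proposition 1.1(b) rests.

There is an obstacle to using $v$ as an embedding of $L_p$ into $\ell_2$. On $N$ points, it may contract distances by the factor $(\log N)^{1/2-1/p}$, while a typical distance is not contracted. Hence it need not distinguish the neighborhoods of different points of a net. Moreover, $\|v(z)\|_2$ has a heavy upper tail, which is the source of the factor $1/(p-1)$.

We therefore use $v$ only infinitesimally. To each $x\in L_p$ we attach a Poisson process whose intensity has logarithmic derivative $-(p-1)v(z)$ in the direction $z$. Averaging over $v$ shows that the law of the process depends on $x$ in a Lipschitz way. On the other hand, independent copies of the process locate $x$, and the number of copies needed is proportional to the local entropy of $D$.

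Section 2 constructs these Poisson processes. Section 3 uses them to select a random center near a given point. In Section 4, selections at different scales are combined to prove Theorem 1.3. Section 5 lists the questions that remain. Section 6 contains a sharp result on random partitions and a lower bound for $\mathsf e_n(L_p)$.

## 2. The random operator and a family of Poisson processes

For probability measures $P$ and $Q$, write
$$\mathrm{TV}(P,Q):=\sup_G|P(G)-Q(G)|=\tfrac12\|P-Q\|_1,$$
and let $P^m$ be the $m$-fold product of $P$. Until the end of the proof of Proposition 2.3, we assume $1<p<2$.

Let $S=[0,1]$. Take independent uniform points $V_1,V_2,\dots$ in $S$ and, independently, the arrival times $\Gamma_1<\Gamma_2<\cdots$ of a Poisson process of rate one. The pairs $(V_j,\Gamma_j)$ form a Poisson process on $S\times(0,\infty)$ with Lebesgue intensity. For $z\in L_p$, put
$$v(z):=\big(\Gamma_j^{-1/p}z(V_j)\big)_{j\ge1}. \tag{2.1}$$
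Up to normalization, this is formula (2.4) of Aurzada, Lifshits and Linde (2009), applied to the identity of $L_p$. We only need $v(z)$ to be defined almost surely for each fixed $z$.

**Lemma 2.1.** *If $v_1,\dots,v_m$ are independent copies of $v$, then*
$$(p-1)\,\mathbf E\Big(\sum_{i=1}^m\|v_i(z)\|_2^2\Big)^{1/2}\le\frac2{\sqrt\pi}\Big(\frac{2m}{2-p}\Big)^{1/p}\|z\|_p .$$

**Proof.** Let $\Gamma(\cdot)$ be Euler's function. For $a\ge0$ and $0<q<1$, we have
$$\int_0^\infty\big(1-e^{-at^{-1/q}}\big)\,dt=a^q\,\Gamma(1-q). \tag{2.2}$$
The formula for the Laplace functional of a Poisson process and (2.2) with $q=p/2$ give the mixture identity
$$\mathbf E\,e^{-s\|v(z)\|_2^2}=\exp\big(-\Gamma(1-p/2)\,s^{p/2}\|z\|_p^p\big),\qquad s>0 .$$
Thus $Y:=\sum_i\|v_i(z)\|_2^2$ satisfies $\mathbf Ee^{-sY}=\exp(-as^{p/2})$, where $a=m\Gamma(1-p/2)\|z\|_p^p$. Applying (2.2) with $q=1/2$ and then with $q=1/p$, we get
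$$\sqrt\pi\,\mathbf E\sqrt Y=\int_0^\infty\big(1-\mathbf Ee^{-Yt^{-2}}\big)\,dt=a^{1/p}\,\Gamma(1-1/p).$$
Since $\Gamma(t)\le1/t$ for $0<t\le1$, we have $\Gamma(1-p/2)\le2/(2-p)$ and $(p-1)\Gamma(1-1/p)\le2$. The assertion follows. □

Next, we compare the laws of finite Poisson processes. Fix a $\sigma$-finite measure space $(W,\nu)$. For an integrable $f\ge0$, let $Q(f)$ be the law of the Poisson process with intensity $f\,d\nu$. Part (a) of the following lemma is classical.

**Lemma 2.2.**

(a) *For integrable $f,g\ge0$,*
$$1-\mathrm{TV}(Q(f),Q(g))\le\exp\Big(-\frac12\int(\sqrt f-\sqrt g)^2\,d\nu\Big).$$

(b) *Let $(f_t)_{0\le t\le1}$ be a jointly measurable family of non-negative integrable functions. Suppose that $t\mapsto f_t(w)$ is absolutely continuous for every $w$ and that $\int_0^1\int|\dot f_t|\,d\nu\,dt<\infty$. If $\Pi_t$ has law $Q(f_t)$, then*
$$\mathrm{TV}(Q(f_0),Q(f_1))\le\int_0^1\mathbf E\Big(\sum_{w\in\Pi_t}\Big|\frac{\dot f_t(w)}{f_t(w)}\Big|^2\Big)^{1/2}dt .$$

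**Proof.** List the points of the process in random order. With respect to the measure $\sum_k\nu^k/k!$ on the disjoint union of the $W^k$, $k\ge0$, this list has density
$$q_f(w_1,\dots,w_k)=e^{-\int f\,d\nu}\prod_{i\le k}f(w_i).$$
Now $1-\mathrm{TV}=\int\min(q_f,q_g)\le\int\sqrt{q_fq_g}$. Summing the exponential series gives (a).

For (b), set $g_t:=\dot f_t/f_t$ where $f_t>0$, and $g_t:=0$ elsewhere. A non-negative function has zero derivative at every interior zero at which it is differentiable. Hence $\dot f_t=g_tf_t$ almost everywhere. For each configuration, $t\mapsto q_{f_t}$ is absolutely continuous, and for almost all $t$,
$$\frac{d}{dt}q_{f_t}=q_{f_t}\Big(\sum_ig_t(w_i)-\int g_tf_t\,d\nu\Big).$$
With $\xi_t:=\sum_{w\in\Pi_t}g_t(w)$, integration yields
$$2\,\mathrm{TV}(Q(f_0),Q(f_1))\le\int_0^1\mathbf E|\xi_t-\mathbf E\xi_t|\,dt .$$

Let $\Pi_t'$ be an independent copy of $\Pi_t$, with corresponding sum $\xi_t'$. Given the superposition of $\Pi_t$ and $\Pi'_t$, its points are assigned to the two processes by independent fair coins. Conditionally, $\xi_t-\xi'_t$ is therefore a sum with independent random signs. The conditional Cauchy–Schwarz inequality gives
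$$\mathbf E|\xi_t-\mathbf E\xi_t|\le\mathbf E|\xi_t-\xi_t'|\le\mathbf E\Big(\sum_{\Pi_t}g_t^2+\sum_{\Pi_t'}g_t^2\Big)^{1/2}\le2\,\mathbf E\Big(\sum_{\Pi_t}g_t^2\Big)^{1/2}.$$
This proves (b). □

For $x\in L_p$, let $Q_x$ be the law of the unordered point configuration
$$\big\{\big(V_j,\ x(V_j)+\Gamma_j^{1/p}\big):j\ge1\big\}\subseteq S\times\mathbb R. \tag{2.3}$$
This is a Poisson process whose intensity at $(s,u)$ is $\rho(u-x(s))$, where $\rho(u):=pu_+^{p-1}$. For a real parameter $x$, such models are familiar from the statistics of densities with power singularities; see Ibragimov and Has'minskii (1981).

**Proposition 2.3.** *For $x,y\in L_p$ and $m\ge1$,*
$$\mathrm{TV}(Q_x^m,Q_y^m)\le(p-1)\,\mathbf E\Big(\sum_{i=1}^m\|v_i(y-x)\|_2^2\Big)^{1/2} \tag{2.4}$$
*and*
$$1-\mathrm{TV}(Q_x,Q_y)\le\exp\Big(-\frac{\|x-y\|_p^p}{8(2-p)}\Big). \tag{2.5}$$

**Proof.** On the window $W_R:=S\times(-\infty,R]$, the process (2.3) has finite total intensity $\int(R-x(s))_+^p\,ds$. The restrictions to these windows generate the $\sigma$-field on configurations. Hence each total variation distance above is the increasing limit, as $R\to\infty$, of the distances between the restrictions.

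Put $z:=y-x$, $x_t:=x+tz$ and $f_t(s,u):=\rho(u-x_t(s))$. Since $p>1$, the function $\rho$ is locally absolutely continuous. By Hölder's inequality,
$$\int_{W_R}|\dot f_t|=\int_S|z(s)|\,\rho(R-x_t(s))\,ds\le p\,\|z\|_p\,\|R-x_t\|_p^{p-1}.$$
So Lemma 2.2(b) applies on the disjoint union of $m$ copies of $W_R$. At the $j$-th point of the configuration (2.3) for $x_t$,
$$\frac{\dot f_t}{f_t}\big(V_j,\,x_t(V_j)+\Gamma_j^{1/p}\big)=-(p-1)\,\Gamma_j^{-1/p}z(V_j).$$
This is the $j$-th coordinate of $-(p-1)v(z)$. Including the points outside the window only increases the sum of squares, and (2.4) follows.

For (2.5), let $\gamma:=(p-1)/2$. By scaling,
$$\int_{S\times\mathbb R}\big(\sqrt{f_0}-\sqrt{f_1}\big)^2=H\|z\|_p^p,\qquad H:=p\int_0^\infty\big(u^\gamma-(u-1)_+^\gamma\big)^2du .$$
For $u\ge1$, concavity gives $u^\gamma-(u-1)^\gamma\ge\gamma u^{\gamma-1}$. Therefore,
$$H\ge1+\frac{\gamma^2}{2-p}=\frac{(1-\gamma)^2}{2-p}\ge\frac1{4(2-p)}.$$
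Apply Lemma 2.2(a) on $W_R$ and let $R\to\infty$. □

The rest of the argument uses only two properties of these laws. Let $1/2\le\theta\le1$ and $A\ge1$. A *$(\theta,A)$-family* on $E$ is a family of probability measures $P_x$, $x\in B(0,7)$, on a common measurable space such that
$$\mathrm{TV}(P_x^m,P_y^m)\le Am^\theta\|x-y\|\qquad\text{for all }m\ge1 \tag{2.6}$$
and
$$\mathrm{TV}(P_x,P_y)\ge1/2\qquad\text{whenever }\|x-y\|\ge1. \tag{2.7}$$

**Corollary 2.4.** *For $1<p<\infty$, the space $L_p$ carries a $(\theta,A)$-family with $\theta=\max(1/p,1/2)$ and $A$ depending only on $p$. If $p\le2$, one can take $A=20$.*

**Proof.** For $1<p<2$, let $P_x:=Q_{\beta x}$ with $\beta^p:=8(2-p)$. Then (2.5) gives (2.7). By (2.4) and Lemma 2.1, (2.6) holds with the constant $2\cdot16^{1/p}/\sqrt\pi\le20$.

For $p\ge2$, we use the Mazur map, as do Naor and Ren (2026). The function $M(t):=2^{p/2-1}|t|^{p/2}\operatorname{sgn}t$ satisfies
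$$|s-t|^{p/2}\le|M(s)-M(t)|\le\tfrac p2\,(2|s|+2|t|)^{p/2-1}|s-t| .$$
By Hölder's inequality, for $x,y\in B(0,7)$,
$$\|x-y\|_p^{p/2}\le\|M\circ x-M\circ y\|_2\le A\|x-y\|_p,\qquad A:=\tfrac p2\,28^{p/2-1}.$$
Let $(e_i)$ be an orthonormal basis of $L_2$ and let $(\xi_i)$ be independent standard normal variables. Define $P_x$ as the law of $(\xi_i+2\langle M\circ x,e_i\rangle)_i$. The usual formula for Gaussian shifts reads
$$\mathrm{TV}(P_x^m,P_y^m)=\mathbb P\big(|\xi_1|\le\sqrt m\,\|M\circ x-M\circ y\|_2\big).$$
This implies (2.6) with $\theta=1/2$, as well as (2.7). For $p=2$, we have $A=1$. □

## 3. Entropy and random selection of centers

In this section and the next, $E$ is a Banach space carrying a $(\theta,A)$-family, and
$$\delta:=\frac1{32A}.$$
Given a finite set of centers and a point $x$ close to it, we want to choose a random center near $x$ whose law varies slowly with $x$. We begin with a bound in terms of the entropy of the whole set. The proof uses the testing device of Yatracos (1985).

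**Lemma 3.1.** *Let $\kappa\ge1$ be an integer and let $T\subseteq B(0,7)$ satisfy $1\le|T|\le e^\kappa$. To every $x\in B(0,7)$ with $\operatorname{dist}(x,T)\le2\delta$, one can assign a probability measure $w_T(x)$ on $T\cap B(x,3)$ so that*
$$\|w_T(x)-w_T(y)\|_1\le CA\kappa^\theta\|x-y\| .$$

**Proof.** For each unordered pair $a,a'\in T$ with $\|a-a'\|\ge1$, use (2.7) and the Hahn decomposition to choose an event $G$ with $|P_a(G)-P_{a'}(G)|\ge1/2$. Let $\mathcal G$ be the collection of these events, so that $|\mathcal G|\le e^{2\kappa}/2$.

Consider a sample of size $m:=96\kappa$, with empirical measure $\hat P$. Call $a\in T$ *accepted* if $|\hat P(G)-P_a(G)|<1/4$ for every $G\in\mathcal G$. Fix an order on $T$. Let $\hat a$ be the first accepted point, or the first point of $T$ if none is accepted. This rule does not involve $x$.

Suppose that the sample has law $P_x^m$, and choose $a_0\in T$ with $\|x-a_0\|\le2\delta$. By (2.6), $\mathrm{TV}(P_x,P_{a_0})\le1/16$. By Hoeffding's inequality, outside an event of probability at most
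$$2|\mathcal G|\,e^{-m/32}\le e^{-\kappa}<1/2,$$
we have $|\hat P(G)-P_x(G)|<1/8$ for all $G\in\mathcal G$. In that case, $a_0$ is accepted. By the choice of $\mathcal G$, any two accepted points are at distance less than one. Consequently,
$$P_x^m\big(\|\hat a-x\|\le2\big)\ge1/2. \tag{3.1}$$

Let $\chi(t):=\min(1,(3-t)_+)$ and
$$u(x):=\big(\chi(\|x-a\|)\,P_x^m(\hat a=a)\big)_{a\in T},\qquad w_T(x):=u(x)/\|u(x)\|_1 .$$
By (3.1), $\|u(x)\|_1\ge1/2$. Since $\chi$ is $1$-Lipschitz, (2.6) gives
$$\|u(x)-u(y)\|_1\le(1+2Am^\theta)\|x-y\|.$$
It remains to note that $\|w_T(x)-w_T(y)\|_1\le2\|u(x)-u(y)\|_1/\|u(x)\|_1$. □

We shall twice use an elementary inequality for mixtures. Let $\alpha,\alpha'$ be finitely supported probability vectors. Let $\mu_k$ and $\mu'_k$ be probability measures, defined when $\alpha_k>0$ and $\alpha'_k>0$, respectively. Splitting off the common weights $\min(\alpha_k,\alpha_k')$, we get
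$$\Big\|\sum_k\alpha_k\mu_k-\sum_k\alpha_k'\mu_k'\Big\|_1\le\|\alpha-\alpha'\|_1+\max_{k:\ \alpha_k\alpha'_k>0}\|\mu_k-\mu_k'\|_1, \tag{3.2}$$
where an empty maximum is zero.

For Theorem 1.3(b), the entropy of the whole set is too crude. The next result applies to an ordered set of centers. Its bound at $x$ depends only on the position of the first center close to $x$.

**Theorem 3.2.** *Let $a_1,\dots,a_N\in B(0,7)$. For those $x\in B(0,7)$ which lie within distance $\delta$ of this list, put*
$$\iota(x):=\min\{l:\|x-a_l\|\le\delta\}.$$
*There are probability measures $w(x)$ on $\{a_1,\dots,a_N\}\cap B(x,3)$ such that*
$$\|w(x)-w(y)\|_1\le CA\big(1+\log\max(\iota(x),\iota(y))\big)^\theta\|x-y\| .$$
*Moreover, $w(x)$ is the unit mass at $a_1$ if $\iota(x)=1$.*

**Proof.** For $k\ge0$, let $T_k:=\{a_l:1+\log l\le2^k\}$. Then $T_0=\{a_1\}$, and Lemma 3.1 applies to $T_k$ with $\kappa=2^k$. Put $\eta_{-1}:=0$ and
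$$\eta_k(x):=\min\Big(1,\big(2-\operatorname{dist}(x,T_k)/\delta\big)_+\Big),\qquad\alpha_k:=\eta_k-\eta_{k-1}.$$
The functions $\eta_k$ are $(1/\delta)$-Lipschitz and increase with $k$. Also, $\eta_k(x)=1$ as soon as $2^k\ge1+\log\iota(x)$. Hence $\alpha(x)$ is a probability vector. If $\alpha_k(x)>0$, then $\operatorname{dist}(x,T_k)<2\delta$. We may thus define
$$w(x):=\sum_k\alpha_k(x)\,w_{T_k}(x).$$
The statements about the support and about $\iota(x)=1$ are immediate.

Let $b\ge0$ be the smallest integer with $2^b\ge1+\log\max(\iota(x),\iota(y))$. Only indices $k\le b$ contribute at $x$ or $y$. By (3.2),
$$\|w(x)-w(y)\|_1\le\Big(\frac{2(b+1)}\delta+CA2^{b\theta}\Big)\|x-y\|.$$
Since $b+1\le2\cdot2^{b/2}\le2\cdot2^{b\theta}$, the claim follows. □

## 4. Descent through the scales and proof of the main result

### 4.1. Selecting a center at every scale

Theorem 3.2 works inside a ball. To treat all of $D$, we use the induction on scales of Naor and Ren (2026): the center chosen at one scale supplies the ball for the next. The new point is that we keep track of the entropy of $D$ near each point and at each scale. Put
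$$h:=\lceil\log_2(64/\delta)\rceil,\qquad\text{so that}\qquad2^{j+4-h}\le\delta2^{j-2}\quad\text{for all }j\in\mathbb Z .$$

**Lemma 4.1.** *Suppose that $D$ is $\lambda$-doubling or that $|D|\le n$. There are numbers $\kappa_j(a)\ge1$ and finite lists $\Lambda(o,j)$ of points of $D\cap B(o,7\cdot2^j)$, where $a,o\in D$ and $j\in\mathbb Z$, with the following properties.*

(i) *Every $a\in D\cap B(o,7\cdot2^j)$ lies within distance $\delta2^{j-1}$ of an entry of $\Lambda(o,j)$ whose index $l$ satisfies $1+\log l\le\kappa_j(a)$.*

(ii) *For fixed $o$ and all large $j$, the list $\Lambda(o,j)$ begins with $o$.*

(iii) *In the doubling case, one can take $\kappa_j(a)=1+h\log\lambda$. In the finite case, one can arrange that*
$$\sum_{j\in\mathbb Z}(\kappa_j(a)-1)\le h\log n,\qquad a\in D .$$

**Proof.** In both cases, we choose points of $D\cap B(o,7\cdot2^j)$ one at a time. A point is *eligible* if its distance from all previously chosen points exceeds $\delta2^{j-1}$. We stop when no eligible point remains.

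In the doubling case, start with $o$ and continue arbitrarily. The set $D\cap B(o,2^{j+4})$ is covered by $\lambda^h$ balls of radius $\delta2^{j-2}$. Each contains at most one chosen point. So the list has at most $\lambda^h$ entries, which proves all assertions.

In the finite case, let $N(a,t):=|D\cap B(a,t)|$. Always choose an eligible point maximizing $N(\cdot,\delta2^{j-2})$, breaking ties in favor of $o$. For large $j$, all points tie, which gives (ii).

Given $a\in D\cap B(o,7\cdot2^j)$, let $a_l$ be the first entry within distance $\delta2^{j-1}$ of $a$. The point $a$ was eligible at each of the first $l$ steps. Hence the balls $B(a_i,\delta2^{j-2})$, $i\le l$, each contain at least $N(a,\delta2^{j-2})$ points of $D$. They are disjoint and lie in $B(a,2^{j+4})$. Thus (i) holds with
$$\kappa_j(a):=1+\log\frac{N(a,2^{j+4})}{N(a,2^{j+4-h})}.$$
The sum in (iii) telescopes to $h\log|D|$. □

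**Proposition 4.2.** *Let $D$ and $\kappa_j$ be as in Lemma 4.1. For $j\in\mathbb Z$ and $x\in E$ with $\operatorname{dist}(x,D)<\delta2^{j-1}$, there is a finitely supported probability measure $\pi_j(x)$ on $D\cap B(x,3\cdot2^j)$ with the following property. If $x$ and $y$ are both at distance less than $\delta2^{j-1}$ from a point $a\in D$, then*
$$\|\pi_j(x)-\pi_j(y)\|_1\le CA\|x-y\|\sum_{i\ge j}2^{-i}\kappa_i(a)^\theta. \tag{4.1}$$

**Proof.** Apply Theorem 3.2 to the list $\Lambda(o,i)$ after the change of variables $x\mapsto2^{-i}(x-o)$. Transform back and call the resulting measures $w^{o,i}(x)$. They are supported on $D\cap B(x,3\cdot2^i)$.

Suppose that $\|x-o\|\le6\cdot2^i$ and $\|x-a\|<\delta2^{i-1}$ for some $a\in D$. Then $a\in B(o,7\cdot2^i)$. By (i), $x$ is within distance $\delta2^i$ of an entry whose index $l$ satisfies $1+\log l\le\kappa_i(a)$. So $w^{o,i}(x)$ is defined. If $y$ satisfies the same two conditions, then
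$$\|w^{o,i}(x)-w^{o,i}(y)\|_1\le CA\,2^{-i}\kappa_i(a)^\theta\|x-y\|. \tag{4.2}$$

Fix $o_*\in D$. Given $x$ and $j$, take $I>j$ so large that $\|x-o_*\|\le\delta2^I$ and that $\Lambda(o_*,i)$ begins with $o_*$ for all $i\ge I$. Let $\pi_I(x)$ be the unit mass at $o_*$, and define
$$\pi_i(x):=\sum_o\pi_{i+1}(x)(\{o\})\,w^{o,i}(x),\qquad i=I-1,\dots,j .$$
Every $o$ with positive weight satisfies $\|x-o\|\le6\cdot2^i$, so the recursion is well defined. By the last assertion of Theorem 3.2, $w^{o_*,i}(x)$ is the unit mass at $o_*$ for $i\ge I$. Thus the result does not depend on $I$.

For two points $x,y$, use the same $I$. By (3.2), step $i$ increases the distance between the two measures by at most the right-hand side of (4.2). Summation gives (4.1). □

### 4.2. Proof of the main result

The last step is an average over $J$ consecutive scales. This device is due to Fakcharoenphol, Harrelson, Rao and Talwar (2003), and it also underlies the first bound in Proposition 1.1(a). It is effective here because (4.1) depends on the local entropies $\kappa_i(a)$.

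**Proof of Theorem 1.3.** By Corollary 2.4, the preceding results apply to $E=L_p$. Let $f:D\to Z$ be $1$-Lipschitz, and define $F$ on the closure $\overline D$ by continuity. Fix an integer $J\ge1$.

*Definition of the extension.* For $x\notin\overline D$, put
$$r(x):=\operatorname{dist}(x,D),\qquad t(x):=\log_2\frac{8r(x)}{\delta}.$$
Let $\psi_j(x)$ be the length of $[j,j+1]\cap[t(x),t(x)+J]$, divided by $J$. Then
$$\sum_j\psi_j(x)=1,\qquad0\le\psi_j(x)\le\frac1J,\qquad\sum_j|\psi_j(x)-\psi_j(y)|\le2|t(x)-t(y)| . \tag{4.3}$$
Furthermore,
$$\psi_j(x)>0\quad\Longrightarrow\quad4r(x)<\delta2^j<2^{J+3}r(x). \tag{4.4}$$
In particular, $\pi_j(x)$ is defined whenever $\psi_j(x)>0$. We set
$$F(x):=\sum_j\psi_j(x)F_j(x),\qquad F_j(x):=\int f\,d\pi_j(x).$$
This is a finite convex combination of values of $f$, with coefficients independent of $f$.

*A local estimate.* Fix $x\notin\overline D$, write $r=r(x)$ and choose $a\in D$ with $\|x-a\|\le5r/4$. Let $\|x-y\|\le r/4$. Then $3r/4\le r(y)\le5r/4$ and
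$$|t(x)-t(y)|\le2\|x-y\|/r. \tag{4.5}$$
Consider any $j$ with $\psi_j(x)+\psi_j(y)>0$. By (4.4), $3r<\delta2^j<2^{J+4}r$. Both $x$ and $y$ are within distance $3r/2<\delta2^{j-1}$ of $a$. So $\pi_j(x)$ and $\pi_j(y)$ are defined, satisfy (4.1) and are supported on $B(a,4\cdot2^j)$. Integrating $f-f(a)$, we obtain
$$\max\big(\|F_j(x)-f(a)\|,\|F_j(y)-f(a)\|\big)\le4\cdot2^j\le CA2^Jr \tag{4.6}$$
and
$$\|F_j(x)-F_j(y)\|\le CA\|x-y\|\sum_{i\ge j}2^{j-i}\kappa_i(a)^\theta. \tag{4.7}$$
Now write
$$F(x)-F(y)=\sum_j\big(\psi_j(x)-\psi_j(y)\big)\big(F_j(y)-f(a)\big)+\sum_j\psi_j(x)\big(F_j(x)-F_j(y)\big).$$
By (4.3) and (4.5)–(4.7),
$$\|F(x)-F(y)\|\le CA\Big(2^J+\sum_i\omega_i\kappa_i(a)^\theta\Big)\|x-y\|,\qquad\omega_i:=\sum_{j\le i}2^{j-i-1}\psi_j(x).$$
The weights $\omega_i$ sum to one and are at most $1/J$. Since $\theta\le1$, Jensen's inequality and Lemma 4.1(iii) give $\sum_i\omega_i\kappa_i(a)^\theta\le\bar\kappa^{\,\theta}$, where
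$$\bar\kappa:=\begin{cases}1+h\log\lambda&\text{in the doubling case},\\1+(h\log n)/J&\text{in the finite case}.\end{cases}$$
With $K:=CA(2^J+\bar\kappa^{\,\theta})$, we have shown that
$$\|F(x)-F(y)\|\le K\|x-y\|\qquad\text{if }\|x-y\|\le r(x)/4. \tag{4.8}$$

*The global estimate.* If $b\in\overline D$, then $r\le\|x-b\|$. By (4.6), after enlarging the constant in $K$,
$$\|F(x)-F(b)\|\le CA2^Jr+\|a-b\|\le K\|x-b\|. \tag{4.9}$$
The resulting bound also holds for $x\in\overline D$.

Let $x,y\in E$ be arbitrary. If the segment $[x,y]$ meets $\overline D$ at a point $b$, apply (4.9) to $x,b$ and to $y,b$. Otherwise, the segment has positive distance from $D$, and we apply (4.8) along a fine subdivision. In both cases, $\|F(x)-F(y)\|\le K\|x-y\|$.

*Choice of $J$.* In the doubling case, take $J=1$. This gives
$$K\le CA(h\log\lambda)^\theta .$$
In the finite case, take $J=\lceil\frac14\log_2\log n\rceil$. Then $J\ge\frac14\log\log n$ and
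$$2^J\le2(\log n)^{1/4}\le2\Big(\frac{\log n}{\log\log n}\Big)^{1/2}.$$
As $\theta\ge1/2$, it follows that
$$K\le CA\Big(\frac{h\log n}{\log\log n}\Big)^\theta .$$
The number $h$ depends only on $A$, and we may take $A=20$ for $1<p\le2$. This proves (a), (b) and (c). □

**Remark.** The proof applies to every Banach space with a $(\theta,A)$-family. For example, let $2\le p<\infty$. By Ricard (2015), the Mazur map from the Schatten class $S_p$ to $S_2$ is Lipschitz on bounded sets, and its inverse is $(2/p)$-Hölder on bounded sets. A suitable multiple of this map can replace $M$ in Corollary 2.4. Hence parts (a) and (b) of Theorem 1.3 hold for $S_p$ with $\theta=1/2$.

## 5. Open questions

### 5.1. Question 1

Is $\mathsf e(L_1,D)=o(\log\lambda)$ for $\lambda$-doubling sets $D$? This is the remaining case of the conjecture of Naor and Ren. They also ask whether $\mathsf e_n(L_1)=o(\log n/\log\log n)$.

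A better choice of the measures $P_x$ cannot answer these questions. Indeed, a $(\theta,A)$-family yields the upper bound $CA(h\log\lambda)^\theta$ for the partition problem of Section 6.1, while the cube used there also lies in $L_1$. So $L_1$ carries no such family with $\theta<1$.

### 5.2. Question 2

What is the true order of $\mathsf e_n(L_p)$? For $1<p\le2$, Theorem 1.3 and Proposition 6.2 below give
$$c(\log n)^{1/(2p)}\le\mathsf e_n(L_p)\le C\Big(\frac{\log n}{\log\log n}\Big)^{1/p}.$$
In (4.7), we bounded the transportation distance between $\pi_j(x)$ and $\pi_j(y)$ by their total variation distance times the diameter of their supports. In view of Theorem 6.1, a smaller exponent would require a finer comparison.

## 6. Examples and applications

### 6.1. Random partitions

The *separation modulus* $\operatorname{sep}(D)$ is the infimum of all $K$ with the following property. For every $\Delta>0$, there is a random partition of $D$ into sets of diameter at most $\Delta$ such that
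$$\mathbb P(x\text{ and }y\text{ lie in different sets})\le K\|x-y\|/\Delta,\qquad x,y\in D.$$
We require these events to be measurable.

For $1\le p\le2$, Charikar *et al.* (1998) found the order $d^{1/p}$ for $\ell_p^d$. For $n$-point subsets of $L_p$, $1<p\le2$, the method of Lee and Naor gives $C(\log n)^{1/p}/(p-1)$; see Naor (2024). Naor and Ren (2026) treat doubling subsets for $p\ge2$. The next theorem covers doubling subsets for $p<2$ and removes the factor $1/(p-1)$.

**Theorem 6.1.** *For $1<p\le2$ and $\lambda\ge2$,*
$$c(\log\lambda)^{1/p}\le\sup\{\operatorname{sep}(D):D\subseteq L_p\text{ is }\lambda\text{-doubling}\}\le C(\log\lambda)^{1/p}.$$
*The same bounds hold for the supremum over sets of at most $\lambda$ points.*

**Proof.** *Upper bound.* Choose $j$ with $6\cdot2^j\le\Delta<12\cdot2^j$. For all $x,y\in D$,
$$\|\pi_j(x)-\pi_j(y)\|_1\le C(\log\lambda)^{1/p}\|x-y\|/\Delta. \tag{6.1}$$
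If $\|x-y\|<\delta2^{j-1}$, this is (4.1) with $a=x$. Otherwise, it holds because the left-hand side is at most $2$.

We now use correlated sampling, in the spirit of Kleinberg and Tardos (2002). Let $(\zeta_z)_{z\in D}$ be independent standard exponential variables. Label $x$ by the point $z$ in the support of $\pi_j(x)$ which minimizes $\zeta_z/\pi_j(x)(\{z\})$, with a fixed rule for ties. Points with equal labels form sets of diameter at most $\Delta$.

Write $\mu=\pi_j(x)$, $\mu'=\pi_j(y)$ and $\tau=\mathrm{TV}(\mu,\mu')$. If $\mu_z\mu'_z>0$, then both labels equal $z$ with probability
$$\Big(\sum_{z'}\max\Big(\frac{\mu_{z'}}{\mu_z},\frac{\mu'_{z'}}{\mu'_z}\Big)\Big)^{-1}\ge\frac{\min(\mu_z,\mu'_z)}{1+\tau}.$$
So the labels agree with probability at least $(1-\tau)/(1+\tau)\ge1-2\tau$. Now apply (6.1).

*Lower bound.* Let $\varepsilon$ be uniform on $\{-1,1\}^d$, and let $\varepsilon^{(i)}$ be obtained by changing its $i$-th sign. Every map $b:\{-1,1\}^d\to\mathbb R^d$ satisfies
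$$1\le d^{-1/p}\max_\varepsilon\|b(\varepsilon)-\varepsilon\|_p+\frac1{2d}\sum_{i=1}^d\mathbf E\big|b_i(\varepsilon)-b_i(\varepsilon^{(i)})\big|. \tag{6.2}$$
Indeed, Hölder's inequality gives
$$\frac1d\sum_i\varepsilon_ib_i(\varepsilon)\ge1-d^{-1/p}\|b(\varepsilon)-\varepsilon\|_p,$$
while $\mathbf E\,\varepsilon_ib_i(\varepsilon)=\frac12\mathbf E\,\varepsilon_i\big(b_i(\varepsilon)-b_i(\varepsilon^{(i)})\big)$.

Take $d=\lfloor\log_2\lambda\rfloor$ and $D=\{-1,1\}^d\subseteq\ell_p^d\subseteq L_p$. This set has at most $\lambda$ points, so it is $\lambda$-doubling. Consider a random partition with $\Delta=d^{1/p}/2$ and constant $K$. Let $b(\varepsilon)$ be the lexicographically first point of the set containing $\varepsilon$. Averaging (6.2) over the partition gives $1\le1/2+2K/\Delta$. Hence $K\ge d^{1/p}/8$. □

### 6.2. A lower bound for extension

For $1\le p\le2$, the lower bounds for $\mathsf e_n(L_p)$ collected in Section 1.2.1 of Naor and Ren (2026) are of order
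$$(\log n/\log\log n)^{\max(1/4,\ 1/p-1/2)}.$$
Inequality (6.2) gives a larger one. The construction adapts the device of moving each point away in its own direction, used by Calinescu, Karloff and Rabani (2005) and by Naor and Rabani (2017).

**Proposition 6.2.** *For $1\le p\le2$, we have $\mathsf e_n(L_p)\ge\frac13\lfloor\log_2n\rfloor^{1/(2p)}$.*

**Proof.** Let $d=\lfloor\log_2n\rfloor$ and $r=d^{1/(2p)}$. In the subspace $\ell_p^d\oplus_p\ell_p^{2^d}$ of $L_p$, consider
$$D:=\{(\varepsilon,re_\varepsilon):\varepsilon\in\{-1,1\}^d\},$$
where $(e_\varepsilon)$ is the standard basis of the second summand. Let $Z$ be $\mathbb R^d$ with the norm $\max(\|\cdot\|_p,\frac r2\|\cdot\|_\infty)$. Distinct points of $D$ are at distance at least $r$, so $f(\varepsilon,re_\varepsilon):=\varepsilon$ is $1$-Lipschitz.

Let $F$ be a $K$-Lipschitz extension of $f$, and put $b(\varepsilon):=F(\varepsilon,0)$. Then
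$$\|b(\varepsilon)-\varepsilon\|_p\le Kr,\qquad|b_i(\varepsilon)-b_i(\varepsilon^{(i)})|\le4K/r .$$
By (6.2), $1\le Krd^{-1/p}+2K/r=3K/r$, that is, $K\ge r/3$. □
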